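# Toric covers of moduli spaces of Calabi–Yau pairs in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hacking, Keel and Yu conjecture that the stable pair compactification of the moduli space of a polarized Calabi–Yau pair with maximal boundary is finitely covered by a toric variety. This was known for toric pairs and for surfaces. We prove it in every dimension, and for every polarization, for pairs with a toric model. The proof uses the minimal model program and no mirror symmetry.

## 1. Introduction

We work over $\mathbb C$. A *maximal pair* $(X,E)$ is a smooth connected projective variety with a simple normal crossing (snc) anticanonical divisor that has a zero-dimensional stratum. Let $\Theta$ be an effective ample divisor containing no 0-stratum. Then $(X,E+\epsilon\Theta)$ is a KSBA stable pair for $0<\epsilon\ll1$. Let $Q$ be the connected component of the coarse moduli space of such triples that contains $(X,E,\Theta)$, and let $\overline Q$ be its closure in the moduli space of stable pairs.

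**Conjecture** [HKY, Conjectures 1.1 and 1.2]. *The space $Q$ is unirational, and there is a finite surjective morphism from a complete toric variety to $\overline Q$.*

### Previous results

- For toric pairs, the conjecture follows from Kapranov–Sturmfels–Zelevinsky [KSZ] and Alexeev [Al]. Ascher and Molcho [AM] identify the related stack of logarithmic stable toric varieties with a toric Chow quotient stack.
- Hacking, Keel and Yu proved it for certain anticanonically polarized del Pezzo pairs.
- Alexeev, Argüz and Bousseau [AAB] proved it for all surfaces, using a double mirror construction.

Mirror families exist in higher dimension [HKY, KWY]. To my knowledge, however, the conjecture was not known for any general class of non-toric pairs of dimension at least three.

### The result

An *elementary blow-up* of an snc pair $(X,E)$ is a blow-up of one of two kinds.

1. The centre is a stratum. The new boundary is the reduced preimage of $E$.
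2. The centre is a smooth connected hypersurface $Z$ in a stratum $S\ne X$, transverse to the smaller strata. The new boundary is the strict transform of $E$.

Both kinds take maximal pairs to maximal pairs. A centre of the second kind is *free* if $\mathcal O_S(Z)$ is the restriction of a line bundle on $X$, and is either ample, or globally generated with $H^1=0$.

**Theorem A.** *Suppose that some toroidal blow-up of a maximal pair is obtained from a smooth projective toric pair by a sequence of elementary blow-ups. If the dimension is at least four, suppose that the centres of the second kind are free. Then, for every $\Theta$, the space $\overline Q$ is the image of a projective toric variety under a finite morphism. In particular, $Q$ is unirational.*

A pair has a *toric model* if some toroidal blow-up of it is the blow-up of a smooth projective toric pair along smooth hypersurfaces in the toric divisors. The hypersurfaces are transverse to the strata, and are disjoint or in general position (compare [GHK2, AG]).

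**Corollary B.** *The conjecture holds in every dimension for pairs with a toric model.*

Indeed, each connected component $Z$ of a centre misses the torus fixed points. So $\mathcal O(Z)$ is globally generated, has no higher cohomology, and comes from the ambient toric variety. These properties survive pullback to the intermediate blow-ups.

For example, one may blow up $\mathbb P^n$ along general hypersurfaces of arbitrary degrees in the coordinate hyperplanes, and take any ample class. Every maximal surface pair satisfies the hypothesis of Theorem A [GHK1, Proposition 1.3], so we also obtain a new proof of the conjecture for surfaces.

We do not prove the conjecture for all maximal pairs, and we do not identify our fan with the secondary fan of [HKY].

### The method

As in [HKY, AAB], the dense torus should come from the coefficients of $\Theta$ in a basis of "theta functions". We construct such a basis on the total space of a family over a torus, using the valuative independence studied by Blum and Liu [BL].

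Independence controls only the generic point of each boundary divisor of the parameter space. The main new step is to control every point, by showing that the leading coefficients of the theta functions vanish nowhere (Theorem 5.3). This rests on Proposition 3.2, which says that a minimal model program that avoids the 0-strata of a general fibre avoids those of every fibre.

## 2. Conventions and quoted results

A *CY pair* is a quasi-projective log canonical (lc) pair $(Y,D)$ together with a rational top form $\Omega$ such that $\operatorname{div}\Omega=-D$. A birational map is *crepant* if it preserves $\Omega$. An *lc place* is a divisorial valuation along which $\Omega$ has a simple pole. The *strata* of an lc pair are its lc centres and the variety itself.

**(F1)** An intersection of strata is a union of strata. A stratum $S$ of a dlt CY pair is a dlt CY pair via the residue form, and its strata are the strata contained in $S$. If a projective dlt CY pair has a 0-stratum, then every stratum contains one [Ko1, Chapters 4 and 7].

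**(F2)** Let $(Y,\Delta)$ be lc, with $\Delta\ge B_1+\dots+B_k$. Suppose the $B_i$ are effective $\mathbb Q$-Cartier Weil divisors that all contain a subvariety $V$. Then $k\le\operatorname{codim}V$. See [K+, 18.22]: one makes the $B_i$ Cartier by index one covers and inducts using adjunction.

**(F3)** Log canonical flips exist. Let $(Y,\Delta)$ be $\mathbb Q$-factorial, dlt and projective over $C$. The minimal model program (MMP) with ample scaling ends with $K+\Delta$ semiample over $C$ in each of the following cases.

- (a) $K+\Delta+G\sim_{\mathbb Q}0$ for some $G\geq0$ with $(Y,\Delta+G)$ lc [Bi1, Theorem 1.1].
- (b) There is a good minimal model over an open subset of $C$ whose preimage meets all strata [HX, Theorem 1.1 and Corollary 2.9].
- (c) $Y\to C$ is birational and $K+\Delta$ is equivalent to an effective exceptional divisor. In this case the MMP contracts that divisor [Bi1, Theorem 3.4].

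**(F4)** Let $(Y,\Delta)$ be snc with coefficients in $[0,1]$, and let $f:Y\to C$ be projective. Let $N$ be a Cartier divisor with $N-K_Y-\Delta$ semiample over $C$. Then every associated prime of $R^qf_*\mathcal O(N)$ is the generic point of the image of a stratum [Fu, Theorem 6.3].

**(F5)** Let $f:Y\to B$ be projective and surjective, with $B$ smooth, and let $y_1,\dots,y_k$ be local coordinates at $b\in B$. If $\Delta\ge0$ and $(Y,\Delta+f^*\operatorname{div}(y_1\cdots y_k))$ is lc, then $(Y,\Delta)$ is a flat family of slc pairs near $b$ [Ko2, 4.54–4.56]. If $K+\Delta$ is also $f$-ample, it defines a morphism to the projective coarse moduli space of stable pairs [Ko2].

**(F6)** Given $n$ and $v$, there is $\epsilon_0>0$ with the following property. Let $(X,E)$ be a projective slc pair of dimension $n$, with $E$ reduced and $K+E\sim_{\mathbb Q}0$. Let $Z$ be an effective ample integral divisor of volume $v$. If $(X,E+\delta Z)$ is slc for some $\delta>0$, then so is $(X,E+\epsilon_0Z)$ [Bi2, Theorem 1.7].

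We always take a rational $\epsilon\le\epsilon_0$ in the definition of $\overline Q$.

## 3. Corners and the minimal model program

Let $T=\mathbb G_m^r$, and let $(Y,D)$ be a CY pair with a morphism $s:Y\to T$. For $b\in T$, put $H_b=\sum_i\operatorname{div}(s_i-b_i)$.

A *corner* is a stratum $x\subset Y$ that is a section of $s$, and along which $s$ is smooth and $D$ is relatively snc. We write $x(b)$ for its point over $b$.

We call $(Y,D)$ *equisingular* if, for every $b\in T$, the pair $(Y,D+H_b)$ is lc and each of its strata contains $x(b)$ for some corner $x$.

An equisingular pair is dlt. Each of its strata $S$ contains a corner and is again equisingular. By (F1), the components of a fibre $S_b$ and their intersections are unions of strata of $(Y,D+H_b)$. Since $S_b$ is smooth at the corners, we obtain:

$$\text{the components of }S_b\text{ are disjoint and have dimension }\dim S-r.\tag{1}$$

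**Lemma 3.1.** *Let $(Y,D)$ be a dlt CY pair, and let $V$ be an open subset of its snc locus that meets every stratum. Any composite $V'\to V$ of elementary blow-ups extends to a projective crepant birational morphism $Y'\to Y$ such that $(Y',D')$ is $\mathbb Q$-factorial dlt and every exceptional divisor meets $V'$.*

*Suppose also that $Y$ is equisingular, that $V$ contains the corners, and that the centres of the second kind miss the corners. Then $Y'$ is equisingular.*

*Proof.* Extend $V'$ to a log resolution of $Y$. Let $G_i$ be the exceptional divisors that miss $V'$, and let $\Delta$ be the closure of the boundary of $V'$ plus $\sum G_i$. Then $\operatorname{div}\Omega+\Delta=\sum a_iG_i$. Every $a_i$ is positive, because $V$ meets every stratum. By (F3c), an MMP over $Y$ contracts the $G_i$ and does not change $V'$. This gives $Y'$.

For the second assertion, $(Y',D'+H_b)$ is crepant over $(Y,D+H_b)$, so it is lc. Each of its strata maps onto a stratum, and therefore meets the fibre over some $x(b)$. Near $x$ the morphism is locally toric. So the stratum contains a torus fixed point of this fibre, and that point lies on a corner. ∎

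By *blowing up strata* we mean applying this lemma to blow-ups of the first kind, with $V$ the snc locus.

We shall often use the following standard fact. Let $Z$ be an effective divisor with no component in $D$. After blowing up strata, the strict transform of $Z$ contains no stratum, and only strata lying over strata contained in $Z$ need to be blown up. To see this, principalize the smallest locally monomial ideal containing $\mathcal O(-Z)$ [Go].

**Proposition 3.2.** *Let $(Y,D)$ be $\mathbb Q$-factorial, equisingular, and projective over an affine $T$-variety $C$. Let $Z$ be an effective Weil divisor containing no corner. Then every step of a $Z$-MMP over $C$ is an isomorphism near each corner, and its output is equisingular.*

*Proof.* The divisor $Z$ contains no stratum. So a $Z$-MMP is an MMP for the dlt pair $(Y,D+\delta Z)$, with $\delta$ small. Let $f$ be the contraction of a $Z$-negative extremal ray. Its exceptional locus lies in $Z$, and hence contains no stratum.

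Suppose that a contracted curve $\Gamma$ passes through $x(b)$, for some corner $x$. Let $S$ be the smallest stratum containing $\Gamma$, and write $\dim S=r+d$. Since $\Gamma$ lies over $b$, we have $d\ge1$.

Let $D_1,\dots,D_d$ be the components of $D$ through $x$ that do not contain $S$. They meet $\Gamma$ and do not contain it. So they are $f$-ample, and they are positive rational multiples of one another modulo pullbacks by $f$.

Let $g:S\to\bar S$ be the Stein factorization of $f|_S$. It is crepant and birational, and it is an isomorphism over the generic point of every stratum of $\bar S$. Put
$$\Delta_j=D_j|_S,\qquad \bar\Delta_j=g_*\Delta_j,\qquad y=g(\Gamma).$$

*Step 1: the image of the exceptional locus of $g$ has dimension at most $r-1$.* Each $\Delta_j$ is $g$-ample, so this image lies in $\bigcap_j\bar\Delta_j$. By (F1), the components of that intersection are strata. Thus $g$ is an isomorphism over their generic points. It follows that they have codimension $d$, and that the image contains none of them.

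*Step 2: $g$ is small over a neighbourhood of $y$.* Suppose an exceptional divisor meets $g^{-1}(y)$. By Step 1,
$$\dim g^{-1}(y)\ge(r+d-1)-(r-1)=d.$$
By (1), the connected set $g^{-1}(y)$ is then a connected component of $S_b$. So $y$ is isolated in $\bar S_b$. This is impossible, because $\bar S_b$ is cut out by $r$ equations in a variety of dimension $r+d$.

*Step 3: the contradiction.* Near $y$, let $S^+\to\bar S$ be the flip for the lc pair $(S,D_S-\delta\Delta_1)$. It is small, and every $-\Delta_j^+$ is $\mathbb Q$-Cartier and relatively ample.

The divisor $\bar\Delta_1$ is not $\mathbb Q$-Cartier at $y$, since $g$ is small and $\Delta_1\cdot\Gamma>0$. Hence the fibre of $S^+$ over $y$ contains a curve. This curve lies in all $d$ divisors $\Delta_j^+$ and in all $r$ divisors $\operatorname{div}(s_i-b_i)$. Its codimension is $r+d-1$. But $(S^+,D_{S^+}+H_b)$ is crepant to $(S,D_S+H_b)$, so it is lc. This contradicts (F2).

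Therefore $f$ is an isomorphism near the corners, and so is its flip if $f$ is small. Let $Y^+$ be the output of the step. The pair $(Y^+,D^++H_b)$ is crepant to $(Y,D+H_b)$, so it is lc. The strata of the two pairs have the same images in the target of $f$. Each such image contains some $f(x(b))$, so $Y^+$ is equisingular. ∎

**Proposition 3.3.** *In the same situation, suppose that a $Z$-MMP ends with $Z$ semiample. Then $\mathcal O_Y(Z)$ is generated by global sections along every corner.*

*Proof.* The MMP preserves $H^0(Z)$, and by Proposition 3.2 it preserves neighbourhoods of the corners. So we may assume that $Z$ is semiample.

Fix a corner $x$. Take a log resolution of $(Y,D)$ that is an isomorphism over the snc locus, and then blow up $x$. Call the composite $\mu:\tilde Y\to Y$, and let $G$ be the divisor over $x$. We have
$$K_{\tilde Y}+\tilde D\sim\sum a_iG_i.$$
Here $\tilde D$ is the union of $G$ and the strict transform of $D$, the $G_i$ are the other exceptional divisors, and the $a_i$ are nonnegative integers. The $G_i$ are disjoint from $G$.

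Put $N=\lceil\mu^*Z\rceil+\sum a_iG_i$. Then $H^0(N)\subset H^0(Y,Z)$, and
$$N-G\sim_{\mathbb Q}K_{\tilde Y}+(\tilde D-G)+(\lceil\mu^*Z\rceil-\mu^*Z)+\mu^*Z.$$
All strata dominate $T$. By (F4), $H^1(N-G)$ is therefore a torsion-free $\mathcal O(T)$-module.

The cokernel of
$$H^0(N)\longrightarrow H^0(G,N|_G)=H^0(x,\mathcal O(Z)|_x)$$
embeds in $H^1(N-G)$. It is a torsion module, because the canonical section has nonzero restriction to $x\cong T$. Hence it vanishes. Since $x$ is affine, the proposition follows. ∎

## 4. Uniform families

Let $(\bar{\mathcal X},\mathcal D)$ be a projective dlt CY pair with a 0-stratum, together with a morphism $s:\bar{\mathcal X}\to(\mathbb P^1)^r$. Put $\mathcal X=s^{-1}(T)$. Assume that:

- $\mathcal X$ is equisingular over $T$;
- $\bar{\mathcal X}\setminus\mathcal X\subset\mathcal D$;
- the generic fibre $(X,E)$ is smooth and snc.

The fibres of $\mathcal X\to T$ are connected, so by (1) they are irreducible of constant dimension.

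For a cocharacter $u$ of $T$, regard $\mathcal X\times\mathbb G_m$ as a family over $T\times\mathbb G_m$ through the map $(s\cdot u(t)^{-1},t)$. Its fibre over $(b,t)$ is $\mathcal X_{b\,u(t)}$. Give it the form $\Omega\wedge dt/t$.

A *$u$-model* is a CY pair $\mathcal Y$, projective over $T\times\mathbb A^1$, together with a crepant birational map $\mathcal X\times\mathbb G_m\dashrightarrow\mathcal Y$ over this base, such that:

- $\mathcal Y$ is equisingular over $T$, and its boundary contains $\{t=0\}$;
- the map is an isomorphism on generic fibres;
- the map is an open immersion near $x\times\mathbb G_m$, for each corner $x$ of $\mathcal X$.

By crepancy, every stratum of $\mathcal Y$ either dominates $T\times\mathbb A^1$ or lies in $\{t=0\}$. Blowing up strata of the latter kind gives another $u$-model.

**Definition.** The family is *uniform* if a $u$-model exists for every $u$. An effective divisor $Z$ on its generic fibre is *tame* if it contains no 0-stratum and, in every $u$-model, its closure is disjoint from each corner that it does not contain.

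A constant family of maximal pairs is uniform.

**Proposition 4.1.** *Each of the following operations on generic fibres takes uniform families to uniform families.*

- *(a) Extension of the base from $T$ to $T\times\mathbb G_m^N$.*
- *(b) Passage to a stratum.*
- *(c) Blow-up of a stratum.*
- *(d) An elementary blow-up along a tame hypersurface $Z$ in a stratum $S$.*

*In (d), any given $u$-model yields a new one which, near the corners, is obtained by blowing up strata.*

*Proof.* For (a), take $\bar{\mathcal X}\times(\mathbb P^1)^N$ and $\mathcal Y\times\mathbb G_m^N$. For (b), take closures. For (c), apply Lemma 3.1 to the closures of the stratum.

For (d), first consider the $0$-model $\mathcal X\times\mathbb A^1$. There the closure of $Z$ contains no corner. By tameness, the closure of $Z$ in $\mathcal X$ misses the corners of $\mathcal X$.

Now work in $\bar{\mathcal X}$ or in a $u$-model. Blow up vertical strata inside the closure of $S$ until the closure $\bar Z$ contains no stratum. By tameness, $\bar Z$ misses the corners. In a $u$-model it also misses the subvarieties $x\times\mathbb G_m$.

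Let $V$ be the union of two open sets: the complement of $\bar Z$ in the snc locus, and the preimage of a small dense open subset of the base. Then $\bar Z\cap V$ is a smooth transverse centre. Lemma 3.1, applied to its blow-up, gives the required models. ∎

## 5. Theta bases

A family $(\theta_i)$ of rational functions on a CY pair is *independent* if
$$w\Big(\sum a_i\theta_i\Big)=\min\{w(\theta_i):a_i\ne0\}$$
for every lc place $w$ and all constants $a_i$. For a fixed $w$, a basis of a finite-dimensional space has this property exactly when it maximizes $\sum w(\theta_i)$ among all bases.

For ample line bundles, the next lemma is due to Blum and Liu [BL, Theorem 1.2], who do not require a 0-stratum. We need arbitrary divisors, and give a proof by standard Frobenius splitting methods [BK].

**Lemma 5.1.** *Let $(Y,D)$ be a projective dlt CY pair with a 0-stratum, and let $A$ be a Weil divisor. Then $V=H^0(Y,A)$ has an independent basis.*

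*Proof.* For each $w$, the bases that maximize $\sum w(\theta_i)$ form a closed subset of the variety of bases. By noetherianity, it suffices to treat finitely many lc places $w_1,\dots,w_k$. Form the Rees algebra
$$R=\bigoplus_{m\ge0,\ \lambda\in\mathbb Z^k}\{f\in H^0(mA):w_j(f)\ge\lambda_j\text{ for all }j\}\;y^m\tau^{-\lambda}.$$
Its part $R_1$ with $m=1$ is a finitely generated graded module of rank $\dim V$ over $\mathbb C[\tau_1,\dots,\tau_k]$. A homogeneous basis of $R_1$ gives the required basis of $V$. So we must show that $R_1$ is free, that is, that $\dim R_1/(\tau)R_1=\dim V$.

Spread the data out over a finitely generated ring. The space $V$, its filtrations and this dimension are preserved at a general closed point. We may therefore work over a perfect field of characteristic $p$.

Let $\mathsf C$ be the Cartier operator, and put $\psi(f)=\mathsf C(f\Omega)/\Omega$. The local formula for $\mathsf C$ gives three properties:

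- $\psi(f^pg)=f\psi(g)$;
- $\psi$ preserves regularity along each prime divisor of $Y$;
- $w_j(\psi f)\ge w_j(f)/p$.

In particular, $\psi(1)$ is constant. It is nonzero, because $\Omega$ has nonzero residue at a 0-stratum. Rescale so that $\psi(1)=1$.

Extend $\psi$ to $R$ by dividing the exponents of $y$ and $\tau$ by $p$, and discarding terms whose exponents are not all divisible by $p$. This is a Frobenius splitting that preserves each ideal $(\tau_j)$. All ideals obtained from these by sums and intersections are preserved, and so are radical. Therefore
$$(\tau_1,\dots,\tau_{j-1})\cap(\tau_j)=\sum_{i<j}(\tau_i)\cap(\tau_j)=\tau_j\,(\tau_1,\dots,\tau_{j-1}).$$
The first equality holds because both sides are radical and have the same zero set. The second follows from the definition of $R$. Thus $\tau_1,\dots,\tau_k$ is a regular sequence, and $R_1$ is free. ∎

Now take a uniform family and an effective divisor $\Theta$ on its generic fibre. Let $\bar\Theta$ be its closure, and put $H=H^0(\mathcal X,\bar\Theta)$.

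A *theta basis* is a set $\theta_1,\dots,\theta_N\in H$ such that the functions $s^m\theta_i$, for $m\in\mathbb Z^r$, form an independent $\mathbb C$-basis of $H$ on $\bar{\mathcal X}$. In particular, it is a basis of $H^0(X,\Theta)$ over $\mathbb C(T)$.

**Lemma 5.2.** *A theta basis exists. It remains a theta basis after extension of the base to $T\times\mathbb G_m^k$.*

*Proof.* Let $\partial$ be the toric boundary of $(\mathbb P^1)^r$, and put $V_k=H^0(\bar{\mathcal X},\bar\Theta+k\,s^*\partial)$. Then $H=\bigcup V_k$. For $l\ge k$, the subspace $V_k\subset V_l$ is defined by inequalities at lc places. So it is spanned by part of any independent basis of $V_l$.

Let $\nu$ be the lexicographic valuation at a 0-stratum. The members of an independent basis have distinct $\nu$-values. Otherwise two leading terms could be cancelled, and a monomial lc place with weights $w_1\gg w_2\gg\cdots$ would violate independence.

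Call $f\in H\setminus 0$ *extremal* if $w(f)\ge w(g)$ for every lc place $w$ and every $g\in H$ with $\nu(g)=\nu(f)$.

Every member $f$ of an independent basis of $V_k$ is extremal. To see this, let $g\in V_l$ have $\nu(g)=\nu(f)$, with $l\geq k$. Let $f'$ be the member of an independent basis of $V_l$ with the same $\nu$-value. Then $f'\in V_k$. Moreover, $f'$ occurs in the expansion of $g$, and $f$ occurs in that of $f'$. Hence $w(g)\le w(f')\le w(f)$.

Extremal elements with the same $\nu$-value have the same value at every lc place. Multiplication by $s^m$ preserves extremality. For $m\ne0$, it changes the value at some component of $s^*\partial$. So $\mathbb Z^r$ acts freely on $\nu(H\setminus0)$.

Choose one extremal element $\theta_i$ for each orbit. The functions $s^m\theta_i$ with $\nu$-value in $\nu(V_k\setminus 0)$ take the same values at lc places as an independent basis of $V_k$. They therefore lie in $V_k$, form a basis of it, and maximize each sum $\sum w$. Thus all the $s^m\theta_i$ form an independent basis of $H$. There are finitely many $\theta_i$, because $H$ has finite rank over $\mathcal O(T)$.

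Finally, an lc place $w$ of the dlt pair $\bar{\mathcal X}\times\mathbb P^1$ is monomial along a stratum. Hence
$$w\Big(\sum f_lt^l\Big)=\min_l\big(w(f_l)+l\,w(t)\big),$$
and $w$ restricts to a nonnegative multiple of an lc place of $\bar{\mathcal X}$. This proves the last assertion. ∎

**Theorem 5.3.** *Suppose that $\Theta$ contains no 0-stratum, and that either $\Theta$ is semiample or $\dim X=2$. Let $(\theta_i)$ be a theta basis. Then, for all units $c_i\in\mathcal O(T)^\times$, the divisor*
$$Z=\Theta+\operatorname{div}\Big(\sum c_i\theta_i\Big)$$
*is tame.*

*Proof.* Let $w$ be the lc place obtained by blowing up a 0-stratum of $X$. Since $1\in H$, independence gives $w(\sum c_i\theta_i)=\min w(\theta_i)=0$. So $Z$ contains no 0-stratum.

Let $\mathcal Y$ be a $u$-model. Suppose the closure of $Z$ does not contain a corner $x$. Over a neighbourhood of $x$, its pullback under blow-ups of strata equals its strict transform. It therefore suffices to find, after such blow-ups, a corner over $x$ that misses the closure of $Z$. So we may blow up strata freely, and may alter $\mathcal Y$ away from its corners.

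From now on, $s$ denotes the morphism $\mathcal Y\to T$. By Lemma 5.2, the functions $s^mt^l\theta_i$ form an independent basis of $H[t^{\pm1}]$.

*Step 1: a semiample model.* Every prime divisor of $\mathcal X\times\mathbb G_m$ is horizontal or meets some $x\times\mathbb G_m$. So it appears on $\mathcal Y$. Let $A$ be the closure of $\Theta$ plus a large multiple of the finitely many prime divisors of $\mathcal Y_{t\ne0}$ that do not appear on $\mathcal X\times\mathbb G_m$. Then
$$H^0(\mathcal Y_{t\ne0},A)=H[t^{\pm1}].\tag{2}$$

Blow up strata in $\{t=0\}$ and replace $A$ by its strict transform, so that $\mathcal Y$ is $\mathbb Q$-factorial and $A$ contains no corner. For small $\delta$, all strata of
$$(\mathcal Y,\ D_{\mathcal Y}-\delta\operatorname{div}t+\delta A)$$
are horizontal. Its generic fibre has a good minimal model, either by semiampleness or by abundance for surfaces. By (F3b) and Proposition 3.2, we may assume that $A$ is semiample. Equation (2) still holds.

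*Step 2: generation along the corners.* Blow up further strata and replace $A$ by its pullback, which is its strict transform. We may arrange that
$$\operatorname{div}\theta_i+A=Z_i+G_i,$$
where $Z_i\ge0$ contains no corner and $G_i$ is supported on the boundary. After multiplying $\theta_i$ by a power of $t$, we have $G_i\ge0$.

We claim that $\mathcal O(Z_i)$ is generated by global sections along the corners. Choose $m$ such that $mA$ is Cartier and globally generated. Consider the line bundle
$$p:\mathbb L=\operatorname{Spec}_{\mathcal Y}\bigoplus_{k\ge0}\mathcal O(kmA)\longrightarrow\mathcal Y,$$
with zero section $\mathbb L_0$. It is projective over an affine $T$-variety. With boundary $D_{\mathbb L}=p^*D_{\mathcal Y}+\mathbb L_0$, it is a $\mathbb Q$-factorial equisingular CY pair, whose corners are those of $\mathbb L_0\cong\mathcal Y$.

The section $\theta_i^m$ is a function on $\mathbb L$ with divisor $\mathbb L_0+m\,p^*(Z_i+G_i)$. So $p^*Z_i\sim_{\mathbb Q}-G$, where $G\ge0$ is supported on $D_{\mathbb L}$. By (F3a), applied to $D_{\mathbb L}-\delta G$, a $p^*Z_i$-MMP ends with a semiample divisor. Apply Proposition 3.3 and restrict to $\mathbb L_0$. This proves the claim.

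*Step 3: $Z_i$ misses every corner.* Fix a corner $x$. For a rational function $f$, let $\operatorname{ord}f$ be the vector of its orders along the boundary components through $x$. At the generic point of $x$, each function $t^l\theta_j/\theta_i$ is a unit times a monomial in the equations of these components. We first show that
$$\operatorname{ord}(t^l\theta_j/\theta_i)\ne0\qquad\text{unless }(j,l)=(i,0).\tag{3}$$
Otherwise this function restricts on $x\cong T$ to a ratio $P(s)/P'(s)$ of nonzero Laurent polynomials. Then $P't^l\theta_j-P\theta_i$ violates independence at the lc place obtained by blowing up $x$.

Now fix $b\in T$, and choose $g\in H^0(Z_i)$ generating $\mathcal O(Z_i)$ at $x(b)$. By (2), we have $g\theta_i\in H[t^{\pm1}]$. Hence
$$g=\sum_{j,l}a_{jl}(s)\,t^l\theta_j/\theta_i,\qquad a_{jl}\in\mathcal O(T).$$
Since $\operatorname{ord}g\ge0$, independence shows that every term has $\operatorname{ord}\ge0$. By (3), every term except $a_{i0}$ vanishes on $x$. So $g|_x=a_{i0}$ is regular on $T$.

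On the other hand, near $x(b)$ we have $g=\text{unit}/\zeta$, where $\zeta$ is an equation of $Z_i$. Therefore $\zeta(x(b))\ne0$.

*Step 4: conclusion.* On $\mathcal Y$, the function defining $Z$ has the form
$$\theta=\sum c_i'(s)\,t^{\gamma_i}\theta_i,$$
with $c_i'\in\mathcal O(T)^\times$ and $\gamma_i\in\mathbb Z$. Let $e$ be a local equation of $A$ at $x(b)$. By Step 3, each summand of $e\theta$ is a unit times a boundary monomial. By (3), the exponents of these monomials are distinct.

Blow up strata to principalize the ideal that the monomials generate. At a corner over $x$, one monomial then strictly divides all the others. So, at every point of that corner, $e\theta$ is a unit times a monomial. The closure of $Z$ therefore misses this corner. ∎

## 6. The toric cover

**Lemma 6.1.** *Let $\rho:T\dashrightarrow\mathbb P^k$ be a rational map. Suppose that for every cocharacter $u$ there is $e\ge1$ such that $(s,\tau)\mapsto\rho(s\,u(\tau)^e)$ is regular along $T\times\{0\}$. Then the closure of the image of $\rho$ is the image of a projective toric variety under a finite morphism.*

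*Proof.* Write $\rho=[f_0:\dots:f_k]$, where the $f_j$ are Laurent polynomials with no common factor. Let $P$ be the convex hull of all their exponents.

Divide the functions $f_j(s\,u(\tau)^e)$ by the lowest power of $\tau$ that occurs. The results have no common factor in the factorial ring $\mathcal O(T)[\tau]$. By regularity, they have no common zero on $\{\tau=0\}$.

Letting $u$ vary, we see that for each face of $P$ the face polynomials of the $f_j$ have no common zero in $T$. So the $f_j$ generate the ample line bundle on the toric variety of $P$. They therefore define a finite morphism with the required image. ∎

**Theorem 6.2.** *Consider a uniform family over $T$. Let $\Theta$ be an effective, semiample and big divisor on its generic fibre, containing no 0-stratum. Consider the log canonical models of the pairs $(X_s,E_s+\epsilon Z)$, for general $s\in T$ and general $Z\in|\Theta_s|$. Their closure in the moduli space of stable pairs is the image of a projective toric variety under a finite morphism.*

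*Proof.* Choose a theta basis $\theta_1,\dots,\theta_N$. Let $T'=T\times\mathbb G_m^N$, with new coordinates $c_i$. By Theorem 5.3, the divisor $Z=\Theta+\operatorname{div}(\sum c_i\theta_i)$ is tame over $T'$. It defines a rational map $\rho$ from $T'$ to the moduli space, with the image closure in question. We verify the hypothesis of Lemma 6.1.

Given a cocharacter $u$ of $T'$, choose a $\mathbb Q$-factorial $u$-model $\mathcal Y$ in which the closure of $Z$ contains no corner. We denote this closure by $Z$ as well. By tameness, it misses every corner. So, for any $b\in T'$, it contains no stratum of $(\mathcal Y,D_{\mathcal Y}+H_b)$. Hence
$$(\mathcal Y,\ D_{\mathcal Y}+\delta Z+H_b)$$
is lc for small $\delta$.

As in Step 1 of Theorem 5.3, (F3b) gives the log canonical model of $(\mathcal Y,D_{\mathcal Y}+\delta Z)$ over $T'\times\mathbb A^1$. It is independent of $\delta$. It remains lc after adding $H_b$, because $H_b$ is pulled back from the base.

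Make a base change $t=\tau^e$ and normalize, with $e$ divisible by the multiplicities of $\operatorname{div}t$. Then $\operatorname{div}\tau$ is reduced. The cover is ramified only along the boundary, so we obtain an lc pair
$$(\mathcal Y',\ \mathcal E'+\delta Z'+\operatorname{div}\tau+H_b),$$
where $\mathcal E'$ is the horizontal boundary. Here $K_{\mathcal Y'}+\mathcal E'\sim0$, and $Z'$ is relatively ample.

By (F5), $(\mathcal Y',\mathcal E'+\delta Z')$ is a stable family near $(b,0)$. By (F6), we may replace $\delta$ by $\epsilon$. Thus $\rho(s\,u(\tau)^e)$ is regular at $(b,0)$ for every $b$. ∎

## 7. Proof of Theorem A

Call a maximal pair $(X,E)$ *covered* if it is the fibre over a point $0$ of a projective family of maximal pairs, over a smooth irreducible variety $B$, such that:

- (C1) every small deformation of $(X,E)$ is induced from this family;
- (C2) every line bundle on $X$ extends to the family;
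- (C3) $B$ is birational to a torus, in such a way that the generic fibre is that of a uniform family.

We shrink $B$ around $0$ whenever necessary. A toric pair is covered with $B$ a point, since $H^1(T_X(-\log E))=H^1(\mathcal O_X)^{\oplus\dim X}=0$.

We use the stability of smooth blow-ups: a small deformation of the blow-up of $X$ along $Z$ is the blow-up of a deformation of $X$ along a deformation of $Z$ [Kod, FN]. For an elementary blow-up of a pair, the deformed centre remains in the deformed stratum. Indeed, the strict transform of each boundary component containing $Z$ has degree one on the lines in the exceptional fibres, and this persists under deformation.

**Proposition 7.1.** *The blow-up of a covered pair along a stratum, or along a free centre, is covered.*

*Proof.* For a stratum, blow it up in the family and use Proposition 4.1(c).

Let $Z\subset S$ be a free centre. By (C2), $\mathcal O_S(Z)$ extends to a line bundle $M$ on the family of strata. We have $H^1(S,\mathcal O(Z))=0$. In the ample case this is logarithmic Kodaira vanishing. So the spaces of sections of $M$ form a vector bundle near $0$, and $M$ is semiample on the generic fibre.

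Let $B'$ be a neighbourhood, in this vector bundle, of an equation of $Z$. Blow up the universal hypersurface over $B'$.

Condition (C1) follows from stability of blow-ups, since $S$ is rational and line bundles on it therefore deform uniquely. Condition (C2) holds because the only new generator of the Picard group is the exceptional divisor.

A theta basis of $M$ identifies $B'$ birationally with $T\times\mathbb G_m^N$. The universal hypersurface is tame by Theorem 5.3. Proposition 4.1(d) now gives (C3). ∎

In dimension two every centre of the second kind is free. In dimension three a centre may exist only for special moduli. We handle this using the description of periods of surface pairs from [GHK3].

**Proposition 7.2.** *Every threefold pair obtained from a smooth projective toric pair by elementary blow-ups is covered.*

*Proof.* *The parameter torus.* Compare each stage of the sequence with the toric variety obtained by performing only the blow-ups of strata. The two are isomorphic near their 0-strata. This identifies each 1-stratum with a toric curve.

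Mark the points at which the centres of the second kind meet the 1-strata. Their positions define a point $p^0$ of a torus $P$, which is a product of one-dimensional orbits.

A blow-up of the second kind changes the boundary surfaces only by blowing up marked points. It twists the two normal line bundles of a 1-stratum by marked points. Consequently, the exceptional surface over a 1-stratum differs from its toric counterpart by elementary transformations over marked points or their lifts.

Thus every boundary surface belongs to a family over $P$ with constant boundary cycle. This family is obtained from a constant toric surface by blowing up and down boundary points whose positions are coordinates of $P$, up to inversion. All line bundles extend over the family. Their restrictions to the boundary cycle vary by characters of $P$, with values in $\operatorname{Pic}^0=\mathbb G_m$. Indeed, this holds for toric classes and for exceptional classes, and it is inherited by blow-downs.

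Let $Z\subset S$ be a curve that occurs as a centre of the second kind. Let $\tilde S$ be the blow-up of $S$ at the marked points of $Z$. The strict transform $\tilde Z$ is disjoint from the boundary cycle $\partial\tilde S$. By the previous paragraph, the condition that $\mathcal O(\tilde Z)$ stay trivial on $\partial\tilde S$ has the form $\chi(p)=\chi(p^0)$, for a character $\chi$.

Impose these equations for all such curves, and let $P_1$ be the component of the solution set through $p^0$. It is a translate of a subtorus, so it is itself isomorphic to a torus.

*The family.* Start with the constant toric family over $P_1$, and perform the blow-ups in order. We maintain (C2) and (C3). Blow-ups of strata are handled by Proposition 4.1(c).

At each stage, with current base torus $T$, the family of a 1-stratum is $\mathbb P^1\times T$, with its toric coordinate $z$. For the divisor $\{z=1\}$, the functions $1/(z-1)$ and $z/(z-1)$ form a theta basis. A marked point has equation $z=p$ with $p\in\mathcal O(T)^\times$, so it is tame by Theorem 5.3. Proposition 4.1(d) therefore handles centres that are points. It also shows that the surfaces $\tilde S$ form uniform families.

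For a curve $Z\subset S$, let $M$ be the extension of $\mathcal O(\tilde Z)$ over the current base $B$. By the choice of $P_1$, on every fibre there is an exact sequence
$$0\to M\otimes\omega_{\tilde S}\to M\to\mathcal O_{\partial\tilde S}\to0.$$
Since $\tilde S$ is rational and $\tilde Z$ is smooth and connected, the first term has no higher cohomology at $0$, and hence none nearby. So $h^0(M)$ is constant near $0$.

As before, replace $B$ by an open subset of the vector bundle of sections. By the surface case of Theorem 5.3, the universal curve is tame on $\tilde S$. By the last assertion of Proposition 4.1, its image in $S$ is tame too. We may therefore blow it up.

Finally, we check (C1). A small deformation of the resulting pair deforms the whole sequence of blow-ups. Its marked points satisfy the equations above, so they lie in $P_1$. Its curve centres belong to the linear systems just used. Hence it is induced from our family. ∎

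*End of the proof of Theorem A.* Let $(X_0,E_0,\Theta)$ be the given triple, and let $\mu:(X,E)\to(X_0,E_0)$ be the toroidal blow-up in the hypothesis. By Propositions 7.1 and 7.2, $(X,E)$ is covered by a family over some $B$.

Deformations of $(X_0,E_0)$ are unobstructed [Ia]. We also have $H^i(\mathcal O_{X_0})=0$ and $H^i(\mathcal O(k\Theta))=0$ for $i,k>0$. The first holds by rationality, and the second by logarithmic Kodaira vanishing. The same statements hold at every point of $Q$, since the varieties parametrized by $Q$ are rationally connected. So the moduli stack of triples is smooth, and $Q$ is irreducible.

Extend $L=\mu^*\mathcal O(\Theta)$ to the family over $B$. The positive powers of $L$ have no higher cohomology at $0$, so all their sections extend. Hence $L$ is relatively semiample and big near $0$, and its ample model is a deformation of $(X_0,E_0)$.

Every small deformation of $(X_0,E_0)$ lifts to one of $(X,E)$, by performing the same toroidal blow-up. By (C1), the members of the linear systems $|L_b|$ therefore give a neighbourhood of $(X_0,E_0,\Theta)$ in $Q$. Since $Q$ is irreducible, their log canonical models are dense in $\overline Q$.

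By (C3) and Theorem 6.2, $\overline Q$ is the image of a projective toric variety under a finite morphism. ∎
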